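\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\UNIF}{\mathrm{UNIF}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\bP}{\mathbf P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{\Large\bf $L^{1+\varepsilon}$ condition for dimension drop on Galton--Watson trees\\ and for branching Hunt processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Kesten--Stigum limit defines a measure of maximal dimension on the boundary of a supercritical branching tree. Lyons, Pemantle and Peres conjectured in 1995 that on a Galton--Watson tree every other flow rule has smaller dimension. We prove that the conjecture holds if and only if the offspring law has a finite moment of some order $p>1$. In particular, the $L\log L$ condition is not enough. More generally, a flow rule has an absolutely continuous stationary law whenever its dimension exceeds $\lambda/\alpha$, where $\lambda$ is the growth rate and $\alpha$ is the supremum of the orders of the finite moments. This threshold is sharp for every offspring law. The same results are proved for branching Hunt processes.
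\end{abstract}

\section{Introduction}

Let $\{Z_n\}$ be a Galton--Watson process whose offspring variable $L$ satisfies $L\ge1$ and $1<m:=EL<\infty$. By the theorem of Kesten and Stigum \cite{KS}, the limit $W$ of $Z_n/m^n$ is non-degenerate exactly when $E(L\log L)<\infty$. In that case there is a natural random ray in the family tree: from each vertex, move to a child with probability proportional to the value of $W$ for the subtree of that child. The law of this ray is the \emph{limit uniform measure} $\UNIF$. It is also the conditional law of the spine in the proof of the Kesten--Stigum theorem in \cite{LPP1}. Its Hausdorff dimension is $\log m$, the dimension of the whole boundary \cite{Ha,LPP2}.

Any way of choosing the next vertex that depends only on the subtree of the current vertex is called a \emph{flow rule}. Other examples are the uniform choice among children and the harmonic measures of simple and biased random walks. Lyons, Pemantle and Peres \cite[Section 7]{LPP2} conjectured that
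\begin{equation}\label{conj}
\text{every flow rule other than $\UNIF$ has dimension less than $\log m$.}
\end{equation}
They proved this for rules under which the subtree seen from the ray has a stationary law that is absolutely continuous with respect to the Galton--Watson law. Such laws have been constructed one example at a time, by regeneration arguments or explicit formulas; see \cite{LPP2,LPP3,CL,Lin,Rou} and \cite[Chapter 17]{LP}. As far as we know, there has been no general existence theorem for them, and \eqref{conj} has remained open even for bounded $L$.

Liu, Ren and Song \cite{LRS} carried the spine method over to branching Hunt processes and expressed the $L\log L$ criterion there through the parameters of the model. See \cite{AH} for earlier work, and \cite{AD,BBC} for recent work, on infinite type spaces. These results tell us when the limit uniform measure exists. Here we determine when it is the only flow rule that sees the full growth of the population, both for Galton--Watson trees and in the setting of \cite{LRS}. We now describe the two models.

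In the \emph{Galton--Watson model}, time runs over the non-negative integers, and each particle splits one unit of time after its birth. We write $p_k=P(L=k)$ and $\lambda=\log m$. The type space $E$ is a single point, $\phi=1$, and $\nu_0$ is the unit mass on $E$.

In the \emph{Hunt model}, time is continuous and $E$ is a locally compact separable metric space with a Radon measure $\fm$. Particles move independently as a Hunt process $\{Y_t,\Pi_x\}$ that has transition densities with respect to $\fm$. They are removed when this process dies. A particle at $y$ splits at rate $\beta(y)$, and leaves $k$ children at $y$ with probability $p_k(y)$. As in \cite{LRS}, $p_0=p_1=0$, and the functions $\beta$ and $A=\sum_kkp_k$ are bounded and measurable.

In both models, $X_t$ is the point measure of the particles alive at time $t$, and $P^x$ is the law of the process started from one particle at $x$. The mean semigroup is $T_tg(x)=P^x\langle g,X_t\rangle$. In the Hunt model
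$$
T_tg(x)=\Pi_x\Big[\exp\Big(\int_0^t((A-1)\beta)(Y_s)\,ds\Big)g(Y_t)\Big],
$$
and we make the following assumption.

\begin{assumption}\label{ass}
There are a number $\lambda>0$, a bounded function $\phi>0$ and a probability measure $\nu_0=\widetilde\phi\,\fm$ with $\widetilde\phi>0$, such that $\nu_0(\phi)=1$, $T_t\phi=e^{\lambda t}\phi$ and $\nu_0T_t=e^{\lambda t}\nu_0$. Moreover, for some constant $C$,
\begin{equation}\label{IU}
C^{-1}\phi(x)\nu_0(g)\le T_1g(x)\le C\phi(x)\nu_0(g),\qquad x\in E,\ g\ge0 .
\end{equation}
\end{assumption}

\begin{remark}
After a change of the unit of time, Assumption \ref{ass} follows from Assumptions 1.1--1.3 of \cite{LRS}. Indeed, ultracontractivity makes $\phi$ bounded, intrinsic ultracontractivity gives \eqref{IU}, and the lower bound in \eqref{IU} makes $\widetilde\phi$ integrable. Thus the examples in \cite{LRS} are covered, among them uniformly elliptic diffusions in bounded Lipschitz domains and symmetric stable processes in bounded open sets. In the Galton--Watson model the eigenvalue relations and \eqref{IU} hold trivially.
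\end{remark}

The process $M_t=e^{-\lambda t}\langle\phi,X_t\rangle$ is a non-negative martingale, and we call its limit $W$. Let $\Lambda$ be the law of $L$ in the Galton--Watson model. In the Hunt model, put
$$
\Lambda(B)=\int_E\widetilde\phi(y)\beta(y)\sum_kp_k(y)\one_B(k\phi(y))\,\fm(dy),\qquad B\subset(0,\infty).
$$
Then $\int r\,\Lambda(dr)<\infty$. The criteria of \cite{KS} and \cite{LRS} for the non-degeneracy of $W$ both read $\int r\log^+r\,\Lambda(dr)<\infty$. Our results involve instead the exponent
\begin{equation}\label{alpha}
\alpha=\sup\Big\{p\ge1:\ \int r^p\,\Lambda(dr)<\infty\Big\}\in[1,\infty].
\end{equation}

Let $\Omega$ be the space of family trees, marked with the lifetimes and paths of the particles, that have finitely many fissions in each bounded time interval. Let $\{\cF_t\}$ be the natural filtration. We use the following notation.
\begin{itemize}
\item If a particle $v$ splits, then $\zeta_v$, $y_v$ and $r_v$ are the time, the place and the number of children of this fission.
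\item $\omega^v$ is the tree formed by $v$ and its descendants, with time counted from the birth of $v$. We say that $v$ \emph{lies in} a set $B\subset\Omega$ if $\omega^v\in B$.
\item $L_t$ is the set of particles alive at time $t$. For $u\in L_t$, $\omega^{u,t}$ is the tree formed by $u$ and its descendants from time $t$ on.
\item $S=\{L_t\neq\emptyset\text{ for all }t\}$ is the survival event. A particle \emph{survives} if it lies in $S$. A \emph{ray} is a line of descent that is alive at all times.
\end{itemize}
We work under the probability $\nu=\int\nu_0(dx)P^x$, to which ``a.s.'' refers. Since $Y$ has transition densities, the almost sure statements of our theorems also hold under each $P^x$. We have $\nu(S)>0$; this is standard, and also follows from Lemmas \ref{l:mom}(2) and \ref{l:G} below.

\begin{definition}
A \emph{flow rule} $\Theta$ is a measurable map that assigns a probability vector on $\{1,\dots,r\}$ to the subtrees $(\omega^{v1},\dots,\omega^{vr})$ of the children of a fission. We require that a.s., at each fission with a surviving child, the children of positive probability are exactly the surviving ones.
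\end{definition}

For $\omega\in S$, using these probabilities at successive fissions produces a random ray $\xi$, whose law we denote by $\Theta_\omega$. Let $\xi_t\in L_t$ be the particle of the ray at time $t$, and let $\Theta_\omega(u)$ be the probability that $\xi$ passes through $u$. Put
$$
\bP(d\omega,d\xi)=\nu(d\omega\mid S)\,\Theta_\omega(d\xi),\qquad D_t=-\log\Theta_\omega(\xi_t),\qquad \omega_t=\omega^{\xi_t,t}.
$$
The process $\{\omega_t\}$ is Markov. A \emph{stationary law} of $\Theta$ is an invariant probability measure $\mu$ of this process with $\mu\ll\nu$. The \emph{dimension} of $\Theta$ is
$$
\dim\Theta=\bP\text{-}\operatorname*{ess\,sup}\ \liminf_{t\to\infty}D_t/t .
$$
Let two rays that separate at time $t$ be at distance $e^{-t}$. By Billingsley's lemma and Lemma \ref{l:01} below, $\dim\Theta$ is, a.s.\ on $S$, the least Hausdorff dimension of a Borel set carrying $\Theta_\omega$. This is the dimension meant in \eqref{conj}. It never exceeds $\lambda$, by Lemma \ref{l:erg}.

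If $W$ is non-degenerate, $\UNIF$ is the rule that chooses a child $v$ with probability proportional to $W(\omega^v)$. We identify two rules if they give the same $\Theta_\omega$ for a.e.\ $\omega\in S$.

Our main results are the next two theorems. They hold in both models.

\begin{thm}\label{t:stat}
\begin{enumerate}
\item[\rm(1)] If $\dim\Theta>\lambda/\alpha$, then the flow rule $\Theta$ has a stationary law. This law is unique and equivalent to $\nu$ on $S$, and $D_t/t\to\dim\Theta$, $\bP$-a.s.
\item[\rm(2)] If $\alpha<\infty$, there is a flow rule that has no stationary law and satisfies $\liminf_{t\to\infty}D_t/t=\lambda/\alpha$, $\bP$-a.s. It can be chosen invariant under relabelling of the particles.
\end{enumerate}
\end{thm}

\begin{thm}\label{t:drop}
The following statements are equivalent.
\begin{enumerate}
\item[\rm(i)] $\int r^p\,\Lambda(dr)<\infty$ for some $p>1$.
\item[\rm(ii)] $W$ is non-degenerate, and every flow rule other than $\UNIF$ has dimension less than $\lambda$.
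\end{enumerate}
\end{thm}

\begin{corollary}\label{c:GW}
In the Galton--Watson model, the conjecture \eqref{conj} is true if and only if $EL^p<\infty$ for some $p>1$. If all moments of $L$ are finite, then a flow rule has a stationary law if and only if its dimension is positive.
\end{corollary}

For example, \eqref{conj} fails when $p_k$ is proportional to $k^{-2}(\log k)^{-3}$ for $k\ge2$, although $E(L\log L)<\infty$.

The idea behind Theorem \ref{t:stat}(1) is that different subtrees are independent, so it is hard for many of them to lie in the same small set. We show that the number of lines of descent whose subtrees mostly stay in a small set grows at rate at most about $\lambda/\alpha$, whichever set is chosen. A rule of larger dimension therefore cannot concentrate on small sets. The estimate is in the spirit of the Lasota--Yorke inequality \cite{LY}, and the passage from non-concentration to an invariant density is classical; see \cite{St}. For part (2) we build a rule that travels from one exceptionally large family to the next and spreads its mass at these families, whose sizes increase slowly along the ray. Lemmas \ref{l:01}, \ref{l:erg} and \ref{l:unif} adapt arguments of \cite{LPP2} to our setting.

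Section 2 collects what we need about the spine and about stationary laws. The theorems are proved in Section 3.

\section{Spine decomposition and stationary laws}

Positive constants $c$ and $C$ may change from line to line. They never depend on the starting point $x$. For $f\ge0$ on $\Omega$, put
$$
U_tf(\omega)=\sum_{u\in L_t}f(\omega^{u,t}),\qquad \|f\|=\sup_{y\in E}\frac{P^y(f)}{\phi(y)},
$$
and write $\|B\|=\|\one_B\|$. The branching property and Assumption \ref{ass} give
\begin{equation}\label{e:mean}
\nu(U_tf)=e^{\lambda t}\nu(f)\quad(t\ge0),\qquad \|U_tf\|\le Ce^{\lambda t}\nu(f)\quad(t\ge1).
\end{equation}
In particular $\|S\|\le\|U_11\|\le C$. In the other direction, for each integer $\ell\ge1$ there is $c_\ell>0$ such that
\begin{equation}\label{e:low}
P^x(U_\ell\one_B\ge1)\ge c_\ell\,\phi(x)\nu(B),\qquad B\subset\Omega .
\end{equation}
In the Galton--Watson model this is seen by looking at a single descendant. In the Hunt model, restrict to the event that the first particle does not split before time $\ell$, and use \eqref{IU} together with
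\begin{equation}\label{e:nosplit}
e^{-t\|A\beta\|_\infty}\,T_tg(x)\le\Pi_x\Big[e^{-\int_0^t\beta(Y_s)ds}g(Y_t)\Big]\le T_tg(x).
\end{equation}

Since $T_s\phi=e^{\lambda s}\phi$ and $A\beta$ is bounded, we also have
\begin{equation}\label{e:births}
P^x\sum_{v:\,\zeta_v\le t}r_v\phi(y_v)\le Ce^{\lambda t}\phi(x),
\qquad\text{hence}\qquad
P^x\sum_{v\text{ born in }(0,t]}f(\omega^v)\le Ce^{\lambda t}\phi(x)\|f\| .
\end{equation}
By $\nu_0T_t=e^{\lambda t}\nu_0$, a $\nu$-null set a.s.\ contains no $\omega^v$, and no $\omega^{u,n}$ with $n$ an integer. We will use this without comment.

Finally, we recall Rosenthal's inequality \cite{Ro}. For $p\ge1$ there is $C_p\ge1$ such that, for independent non-negative random variables $V_i$,
\begin{equation}\label{e:ros}
E\Big(\sum_iV_i\Big)^p\le C_p\Big[\sum_iEV_i^p+\Big(\sum_iEV_i\Big)^p\Big].
\end{equation}

\begin{lemma}\label{l:01}
Let $\ell\ge1$ be an integer. Suppose that $Z\subset\Omega$ is measurable, and that for a.e.\ $\omega\in Z$ all the trees $\omega^{u,\ell}$, $u\in L_\ell$, belong to $Z$. Then $\nu(Z^c)=0$ or $\nu(Z\cap S)=0$.
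\end{lemma}

\begin{proof}
Suppose $\nu(Z^c)>0$. On $Z$, a.s.\ all subtrees at the times $n\ell$ belong to $Z$. Applying \eqref{e:low} and $\|S\|\le C$ to each particle alive at time $n\ell$, we get
$$
\nu(Z\mid\cF_{n\ell})\le\exp(-c\langle\phi,X_{n\ell}\rangle),\qquad \nu(S\mid\cF_{n\ell})\le C\langle\phi,X_{n\ell}\rangle .
$$
By L\'evy's zero-one law, both left-hand sides tend to $1$ a.s.\ on $Z\cap S$. The two bounds exclude this, so $\nu(Z\cap S)=0$.
\end{proof}

We next recall the spine decomposition from \cite{LPP1} and \cite[Section 2]{LRS}. The measure $Q$ defined by $dQ=M_t\,d\nu$ on $\cF_t$ can be realized with a distinguished line of descent, the spine. In the Hunt model the position $\widetilde Y$ of the spine is a stationary process with marginal $\phi\nu_0$. Given $\widetilde Y$, fissions with $k$ children occur along the spine as independent Poisson processes with rates $k(\beta p_k)(\widetilde Y_s)$. In the Galton--Watson model the numbers of children along the spine are independent with law $kp_k/m$. If $\mathcal G$ is generated by the motion and the fissions of the spine, then
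\begin{equation}\label{e:spine}
Q(M_t\mid\mathcal G)=e^{-\lambda t}\phi(\widetilde Y_t)+\sum_{v\text{ on the spine},\ \zeta_v\le t}(r_v-1)\phi(y_v)e^{-\lambda\zeta_v}.
\end{equation}

\begin{lemma}\label{l:mom}
\begin{enumerate}
\item[\rm(1)] If $1<p<\alpha$, then $\nu(\langle\phi,X_t\rangle^p)<\infty$ for all $t$.
\item[\rm(2)] If $\alpha>1$, then $W$ is non-degenerate.
\item[\rm(3)] In all cases, $t^{-1}\log\nu(M_t\wedge1)\to0$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the Galton--Watson model this follows from Minkowski's inequality. In the Hunt model, let $V_n(t)$ be the contribution to $\langle\phi,X_t\rangle$ of the generations up to $n$, and let $b_n(t)=\nu(V_n(t)^p)$. Then $b_0\le\|\phi\|_\infty^p$ and $P^yV_n(t)\le e^{\lambda t}\phi(y)$. Condition on the first fission, and apply \eqref{e:ros} and the upper bound in \eqref{e:nosplit}. This gives
$$
b_{n+1}(t)\le\|\phi\|_\infty^p+C_p\int_0^te^{\lambda s}\Big[\|A\beta\|_\infty\,b_n(t-s)+e^{p\lambda t}\int r^p\,\Lambda(dr)\Big]ds .
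$$
On a bounded time interval we thus have $b_{n+1}(t)\le C+C\int_0^tb_n(s)ds$. By induction $b_n(t)\le Ce^{Ct}$ there, and we let $n\to\infty$.

(2) Take $1<p<\alpha\wedge2$. The function $z^{p-1}$ is concave and subadditive, so \eqref{e:spine} gives
$$
\nu(M_t^p)=Q(M_t^{p-1})\le\|\phi\|_\infty^{p-1}+Q\sum_{v\text{ on the spine}}\big(r_v\phi(y_v)e^{-\lambda\zeta_v}\big)^{p-1}\le C+C\int r^p\,\Lambda(dr).
$$
Hence $M_t$ is bounded in $L^p(\nu)$, and $\nu(W)=1$.

(3) Fix $\eta>0$. Let $B_t$ be the event that up to time $t$ no fission on the spine has more than $k_0$ children. If $k_0$ is large, then $Q(B_t)\ge e^{-\eta t}$ for all $t$. This is immediate in the Galton--Watson model. In the Hunt model it follows from Jensen's inequality, because $\nu_0(\phi\beta\sum_{k>k_0}kp_k)\to0$ as $k_0\to\infty$. By \eqref{e:spine}, $Q(M_t\mid B_t)\le C$ with $C\ge1$ independent of $t$. Therefore
$$
2C\,\nu(M_t\wedge1)\ge\nu(M_t;\,M_t\le2C)=Q(M_t\le2C)\ge\tfrac12e^{-\eta t}.\qedhere
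$$
\end{proof}

For a flow rule $\Theta$, the transition operator of $\{\omega_t\}$ is
$$
\cP_tf(\omega)=\sum_{u\in L_t}\Theta_\omega(u)f(\omega^{u,t}),\qquad\omega\in S.
$$
We have $\cP_tf\le U_tf$ for $f\ge0$. By \eqref{e:mean}, $\cP_t$ therefore preserves absolute continuity with respect to $\nu$.

\begin{lemma}\label{l:erg}
Let $\Theta$ be a flow rule.
\begin{enumerate}
\item[\rm(1)] $\limsup_{t\to\infty}D_t/t\le\lambda$, $\bP$-a.s.
\item[\rm(2)] Let $\mu\ll\nu$ be a probability on $S$ with $\mu\cP_\ell=\mu$ for some integer $\ell\ge1$. Then $\mu$ is equivalent to $\nu$ on $S$, and it is the unique stationary law. The time-one shift of $(\omega,\xi)$ is ergodic under $\mu(d\omega)\Theta_\omega(d\xi)$. Moreover, $D_t/t\to\dim\Theta$, $\bP$-a.s., and $\dim\Theta$ is the mean of $D_1$ under this measure.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{e:mean}, for $\eps>0$,
$$
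\bP(D_n\ge(\lambda+\eps)n)\le e^{-(\lambda+\eps)n}\nu(U_n1)/\nu(S)=e^{-\eps n}/\nu(S).
$$
Now use the Borel--Cantelli lemma and the monotonicity of $D_t$.

(2) Let $\rho=d\mu/d\nu$. Since $\mu\cP_\ell(\rho=0)=0$ and $\Theta$ charges every surviving particle, the set $\{\rho>0\}\cup S^c$ satisfies the hypothesis of Lemma \ref{l:01}. Hence $\rho>0$ a.e.\ on $S$.

Let $\mu'$ satisfy the same assumptions as $\mu$. Then $(\mu-\mu')^+\cP_\ell\ge(\mu-\mu')^+$, and equality holds because the masses agree. If this measure were non-zero, its density would be positive a.e.\ on $S$. That is impossible, since $\mu$ and $\mu'$ are probabilities. So $\mu'=\mu$. Taking $\mu'=\mu\cP_t$ shows that $\mu$ is a stationary law.

Let $\Gamma$ be a shift-invariant set of pairs $(\omega,\xi)$, and put $g(\omega)=\Theta_\omega(\Gamma)$. Then $g(\omega_n)$ is a stationary martingale converging to $\one_\Gamma$, so $g\in\{0,1\}$ a.e. By Lemma \ref{l:01} applied to $\{g=0\}\cup S^c$, the function $g$ is a.e.\ constant on $S$. This proves ergodicity. The last assertion follows from the ergodic theorem, since $D_n$ is a Birkhoff sum of $D_1\ge0$.
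\end{proof}

\begin{lemma}\label{l:unif}
Suppose that $W$ is non-degenerate. Then $\UNIF$ is a flow rule that has a stationary law and dimension $\lambda$. Any other flow rule with a stationary law has dimension less than $\lambda$.
\end{lemma}

\begin{proof}
We have $W=e^{-\lambda t}U_tW$ a.s. By Lemma \ref{l:01} applied to $\{W=0\}$, it follows that $W>0$ a.s.\ on $S$. So $\UNIF$ is a flow rule, and
\begin{equation}\label{e:unif}
\UNIF_\omega(u)=e^{-\lambda t}\,W(\omega^{u,t})/W(\omega),\qquad u\in L_t .
\end{equation}
For this rule $\nu(W\cP_tf)=e^{-\lambda t}\nu(U_t(Wf))=\nu(Wf)$. Thus $W\nu/\nu(W)$ is a stationary law.

Now let $\Theta$ be any flow rule with a stationary law $\mu$, and work under $\mu(d\omega)\Theta_\omega(d\xi)$. Put
$$
I_n=\log\frac{\Theta_\omega(\xi_n)}{\UNIF_\omega(\xi_n)}=\lambda n-D_n+\log W(\omega)-\log W(\omega_n).
$$
Since $W(\omega_n)$ is stationary, $I_n/n\to\lambda-\dim\Theta$ in probability. On the other hand, $I_n$ is a Birkhoff sum of $I_1$. The negative part of $I_1$ is integrable, because $e^{-I_1}$ has mean at most $1$. By Lemma \ref{l:erg},
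$$
\lambda-\dim\Theta=\int\mu(d\omega)\sum_{u\in L_1}\Theta_\omega(u)\log\frac{\Theta_\omega(u)}{\UNIF_\omega(u)} .
$$
The inner sum is a relative entropy, and $\mu$ is equivalent to $\nu$ on $S$. So the right-hand side vanishes if and only if $\Theta_\omega$ and $\UNIF_\omega$ agree on $L_1$ for a.e.\ $\omega\in S$. In that case they agree on every $L_n$, which means that $\Theta=\UNIF$.
\end{proof}

\section{Proof of the main results}

We need three lemmas. The first is the key to Theorem \ref{t:stat}(1). The other two provide the building blocks for Theorem \ref{t:stat}(2). For $u\in L_t$ and $s\le t$, we write $\omega^{u,s}$ for the subtree at time $s$ of the ancestor of $u$ alive at that time.

\begin{lemma}\label{l:small}
Suppose that $\alpha>1$ and $h>\lambda/\alpha$. There are an integer $\ell\ge1$ and constants $\eps,\delta,C>0$ and $h'<h$ with the following property. For a measurable set $B\subset\Omega$, let $N_n(B)$ be the number of surviving particles $u\in L_{n\ell}$ such that at most $\delta n$ of the trees $\omega^{u,i\ell}$, $1\le i\le n$, lie outside $B$. Then
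$$
\nu(N_n(B))\le Ce^{h'\ell n}\qquad\text{for all $n$ and all $B$ with }\nu(B)\le\eps .
$$
\end{lemma}

\begin{proof}
Choose $p\in(1,\alpha)$ and $h'',h'$ with $\lambda/p<h''<h'<h$. Let $p'$ be the exponent conjugate to $p$. Fix $\ell$ so large that $2C_pe^{\lambda\ell}\le e^{ph''\ell}$. For $\theta\in(0,1)$, to be chosen below, put $w=\one_B+\theta\one_{B^c}$ and define
$$
F_0=\one_S,\qquad F_{n+1}=U_\ell(wF_n),\qquad a_n=\nu(F_n^p)^{1/p}.
$$
Thus $F_n$ is the sum of $\prod_{i=1}^nw(\omega^{u,i\ell})$ over the surviving $u\in L_{n\ell}$. Consequently
\begin{equation}\label{e:NF}
N_n(B)\le\theta^{-\delta n}F_n .
\end{equation}

Given $\cF_\ell$, the terms of the sum $U_\ell(wF_n)$ are independent. The term of a particle at $y$ has mean at most $\|F_n\|\phi(y)$. By \eqref{e:ros} and \eqref{e:mean},
\begin{equation}\label{e:rec}
a_{n+1}^p\le C_pe^{\lambda\ell}a_n^p+C_p\|F_n\|^p\,\nu(\langle\phi,X_\ell\rangle^p).
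\end{equation}
The last factor is finite by Lemma \ref{l:mom}(1). Since $\|F_0\|\le C$, both $a_0$ and $a_1$ are bounded by a constant that does not depend on $B$ or $\theta$.

For $n\ge1$, \eqref{e:mean} and H\"older's inequality give
$$
\|F_n\|\le Ce^{\lambda\ell}\,\nu(wF_{n-1})\le Ce^{\lambda\ell}\,(\eps^{1/p'}+\theta)\,a_{n-1}.
$$
We can therefore fix $\eps$ and $\theta$ so small that the last term in \eqref{e:rec} is at most $a_{n-1}^p$. Then
$$
a_{n+1}^p\le2C_pe^{\lambda\ell}\max(a_n^p,a_{n-1}^p),\qquad n\ge1,
$$
and so $\nu(F_n)\le a_n\le Ce^{h''\ell n}$. Finally choose $\delta$ with $\theta^{-\delta}\le e^{(h'-h'')\ell}$, and use \eqref{e:NF}.
\end{proof}

Given a number $K$, we call a fission a \emph{hub} if $r_v\phi(y_v)\ge K$. Given also an integer $N$ and a set $G\subset\Omega$, we call a hub \emph{good} if at least $N$ of its children lie in $G$. Let $\sigma(\omega)\in(0,\infty]$ be the time of the earliest good hub of $\omega$.

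\begin{lemma}\label{l:G}
Suppose that $\alpha<\infty$ and $0<\delta<1/3$. For some arbitrarily large $K$, with $N=\lceil K^{1-3\delta}\rceil\ge3$, there are an integer $\kappa$ with $4\le\kappa\le(\alpha/\lambda)\log K$ and a measurable set $G\subset S$, invariant under relabelling, such that
\begin{enumerate}
\item[\rm(1)] $G=\{\sigma\le\kappa\}$;
\item[\rm(2)] $K^{-2\delta}\phi(x)\le P^x(G)\le CK^{-\delta}\phi(x)$ for all $x$, with $C$ independent of $K$;
\item[\rm(3)] $P^x(\sigma\le2)>0$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q=\Lambda([K,\infty))$, so that $q\le C/K$. By \eqref{alpha}, there are arbitrarily large $K$ with $q\ge K^{-\alpha-\delta}$, and we consider only these. Let $\kappa=\lfloor\lambda^{-1}\log(K^{-\delta}/q)\rfloor$. Then $\kappa\to\infty$ as $K\to\infty$, $\kappa\le(\alpha/\lambda)\log K$, and
$$
e^{-\lambda}K^{-\delta}\le qe^{\lambda\kappa}\le K^{-\delta}.
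$$
Let $H_t$ be the event that a hub occurs by time $t$. We claim that, for large $K$,
\begin{equation}\label{e:hub}
2K^{-2\delta}\phi(x)\le P^x(H_\kappa)\le CK^{-\delta}\phi(x),\qquad x\in E.
\end{equation}

Under $P^x$, the mean number of hubs up to time $1$ is at most $C\phi(x)/K$, by \eqref{e:births}. The mean number in $(1,\kappa]$ is at most $Cqe^{\lambda\kappa}\phi(x)$, by \eqref{IU}. This gives the upper bound.

For the lower bound, consider the event that the first fission occurs by time $1$ and is a hub. It shows that $\nu(H_1)\ge cq$; in the Hunt model we use \eqref{e:nosplit} here. By \eqref{e:low},
\begin{equation}\label{e:H2}
P^y(H_2)\ge cq\,\phi(y),\qquad y\in E.
\end{equation}
Apply this to each particle alive at time $t=\kappa-3$. Since $qe^{\lambda t}\le1$ and $t=O(\log K)$, Lemma \ref{l:mom}(3) gives
$$
\nu(H_{\kappa-1})\ge\nu\big(1-\exp(-cqe^{\lambda t}M_t)\big)\ge cqe^{\lambda t}\,\nu(M_t\wedge1)\ge K^{-\delta-o(1)} .
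$$
One more application of \eqref{e:low} proves \eqref{e:hub}.

Let $G^0=\Omega$. Let $G^{n+1}$ be the set of trees that have, by time $\kappa$, a hub with at least $N$ children in $G^n$. These sets decrease, and we put $G=\bigcap_nG^n$. There are only finitely many fissions by time $\kappa$, so (1) holds. By (1), a tree in $G$ contains a line with infinitely many fissions, so $G\subset S$. The upper bound in (2) follows from $G\subset H_\kappa$.

We prove by induction that $P^y(G^n)\ge K^{-2\delta}\phi(y)$ for all $y$. For $n=0$ and large $K$ this holds because $\phi$ is bounded. Assume it for $n$, and consider the first hub, with ties broken by labels. Given the history up to this hub, the number of its children in $G^n$ is binomial with mean at least $K^{1-2\delta}$. If $K$ is large, Chebyshev's inequality shows that this number is at least $N$ with probability at least $1/2$. So $P^x(G^{n+1})\ge\frac12P^x(H_\kappa)$, and \eqref{e:hub} completes the induction. This proves (2).

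The same argument with $G$ in place of $G^n$ shows that the first hub is good with conditional probability at least $1/2$. Together with \eqref{e:H2}, this gives (3).
\end{proof}

With a set $G$ from Lemma \ref{l:G} we associate the following way $R$ of choosing a child. It is defined at every fission that has a child in $G$.
\begin{itemize}
\item At a good hub, choose uniformly among the children in $G$.
\item At any other such fission, choose uniformly among the children $v$ that minimize $\sigma(\omega^v)$.
\end{itemize}
In both cases the chosen child lies in $G$. Starting from $\omega\in G$, the $R$-ray meets only fissions that have a child in $G$. It reaches its first good hub at time $\sigma(\omega)\le\kappa$, and there it moves to one of at least $N$ equally likely children. We call this a \emph{cycle}. The cycles then repeat forever. We say that a ray \emph{sees} a set $B$ at a fission on the ray if some child of that fission lies in $B$.

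\begin{lemma}\label{l:R}
Let $G$ and $G'$ be two sets given by Lemma \ref{l:G}, possibly with different parameters. Let $\omega$ have law $P^x(\cdot\mid G)$, and let the ray follow the choice $R$ associated with $G$.
\begin{enumerate}
\item[\rm(1)] The ray sees $G'$ almost surely.
\item[\rm(2)] The probability that it sees $G'$ during its first $n$ cycles is at most $C_Gn\|G'\|$, where $C_G$ does not depend on $x$, $n$ or $G'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Hubs, good hubs, $\sigma$ and $\kappa$ refer to $G$ unless stated otherwise. We first prove a regeneration property.
\begin{itemize}
\item[$(*)$] Given the place $y$ of the hub that ends the first cycle, and given which of its children lie in $G$, the subtrees of these children are independent with law $P^y(\cdot\mid G)$.
\end{itemize}
Fix a label $v$, and suppose that the fission of $v$ is a good hub with $\zeta_v\le\kappa$. Then $v$ and all its ancestors lie in $G$. So whether the fission of a strict ancestor of $v$ is a good hub does not depend any further on the subtrees of the children of $v$. Neither do the values of $\sigma$ at $v$ and its ancestors, since all hubs below $v$ occur after $\zeta_v$. Hence, given $\omega$, the probability that $\omega\in G$ and the first cycle ends at $v$ has the form
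$$
\Phi_v\cdot\one\{\text{at least $N$ children of $v$ lie in }G\},
$$
where $\Phi_v$ is a function of the tree with the subtrees of the children of $v$ removed. Given that tree, these subtrees are independent with law $P^{y_v}$. Summing over $v$ proves $(*)$. In particular, the law of the tree at the start of any cycle is a mixture of the laws $P^y(\cdot\mid G)$.

(2) A cycle lasts at most $\kappa$. If it starts with law $P^y(\cdot\mid G)$, then by \eqref{e:births} and Lemma \ref{l:G}(2) it sees $G'$ with probability at most
$$
Ce^{\lambda\kappa}\phi(y)\|G'\|/P^y(G)\le Ce^{\lambda\kappa}K^{2\delta}\|G'\| .
$$
Now sum over the $n$ cycles.

(1) Let $B$ be the event that the first fission occurs by time $1$ and has two children, one with a good hub for $G$ and another with a good hub for $G'$, each within time $2$ of its birth. By Lemma \ref{l:G}(3), $\nu(B)>0$. A tree with a time-one subtree in $B$ has good hubs of both kinds by time $4$, so it belongs to $G\cap G'$. By \eqref{e:low} and Lemma \ref{l:G}(2),
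$$
c':=\inf_yP^y(G'\mid G)>0.
$$
For $\omega\in G$, let $g(\omega)$ be the probability that the $R$-ray never sees $G'$, and put $\gamma=\sup_yP^y(g\mid G)$. At the end of the first cycle, pick a second child in $G$ uniformly among those not chosen by the ray. If the ray never sees $G'$, then this second child is not in $G'$, and the ray continued from the chosen child never sees $G'$. By $(*)$, $\gamma\le(1-c')\gamma$. Hence $\gamma=0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:stat}(1).]
By Lemma \ref{l:erg}(1), the hypothesis forces $\alpha>1$. Choose $h$ with $\lambda/\alpha<h<\dim\Theta$, and take $\ell,\eps,\delta,h'$ from Lemma \ref{l:small}. By the definition of $\dim\Theta$, there is $c_0>0$ such that $\bP(D_{n\ell}\ge h\ell n)\ge2c_0$ for all large $n$. If $\nu(B)\le\eps$, then
$$
\bP\big(D_{n\ell}\ge h\ell n,\ \#\{1\le i\le n:\omega_{i\ell}\notin B\}\le\delta n\big)\le\frac{e^{-h\ell n}\nu(N_n(B))}{\nu(S)}\le Ce^{-(h-h')\ell n}.
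$$
Let $\mu_i$ be the law of $\omega_{i\ell}$ under $\bP$, and let $\bar\mu_n=n^{-1}\sum_{i=1}^n\mu_i$. It follows that, for all large $n$,
$$
\bar\mu_n(B^c)\ge c_0\delta\qquad\text{for every $B$ with }\nu(B)\le\eps .
$$
Let $\rho_n=d\bar\mu_n/d\nu$. Taking $B=\{\rho_n>1/\eps\}$ gives $\nu(\rho_n\wedge\eps^{-1})\ge c_0\delta$.

Pass to a subsequence along which, for each integer $a\ge1$, the functions $\rho_n\wedge a$ converge weakly in $L^2(\nu)$ to some $\rho^a$. These limits increase with $a$ to a function $\rho$. It vanishes off $S$ and satisfies $c_0\delta\le\nu(\rho)\le1$.

Fix $a$ and an integer $a'\ge ae^{\lambda\ell}$. The image of the measure $(\rho_n\wedge a)\nu$ under $\cP_\ell$ is at most $\bar\mu_n+\mu_{n+1}/n$. By \eqref{e:mean}, it is also at most $a'\nu$. So, for bounded $f\ge0$,
$$
\nu\big((\rho_n\wedge a)\,\cP_\ell f\big)\le\nu\big((\rho_n\wedge a')f\big)+\|f\|_\infty/n .
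$$
Letting $n\to\infty$ and then $a\to\infty$ gives $(\rho\nu)\cP_\ell\le\rho\nu$. The two sides have the same mass, so they are equal. Lemma \ref{l:erg}(2), applied to $\rho\nu/\nu(\rho)$, completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:stat}(2).]
We will choose sets $G_1,G_2,\dots$ from Lemma \ref{l:G}, with parameters $\delta_j=1/(j+3)$, $K_j$, $N_j$, $\kappa_j$ and associated choices $R_j$. Whatever the $K_j$ are,
\begin{equation}\label{e:hj}
h_j:=\frac{\log N_j}{\kappa_j}\ge(1-3\delta_j)\frac\lambda\alpha .
\end{equation}
We will have $\|G_j\|\le2^{-j}$ for $j\ge2$. The \emph{index} of a fission is the largest $j$ such that one of its children lies in $G_j$, or $0$ if there is none. By \eqref{e:births}, a.s.\ all indices are finite.

Let $\Theta^\infty$ use $R_j$ at fissions of index $j\ge1$, and choose uniformly among the surviving children at all other fissions. Define $\Theta^j$ in the same way from $G_1,\dots,G_j$ only. These are auxiliary choices, which need not charge every surviving child.

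\medskip
\emph{Step 1: choice of the sets.} Fix any $G_1$, and let $\omega$ have law $\nu(\cdot\mid G_1)$. We couple all the rays by attaching independent uniform variables to the particles and using them to make the choices. Then the $\Theta^{j+1}$-ray agrees with the $\Theta^j$-ray until it sees $G_{j+1}$.

Let $\tau_1=0$. For $j\ge2$, let $\tau_j$ be the first time at which the $\Theta^j$-ray sees $G_j$. From time $\tau_j$ on, that ray follows $R_j$. Given its birth place $y$, the subtree of any particle has law $P^y$. So Lemma \ref{l:R}(1) shows that a.s.\ the $R_j$-ray from each particle lying in $G_j$ sees $G_{j+1}$. By induction, every $\tau_j$ is a.s.\ finite.

Suppose that $G_1,\dots,G_j$ have been chosen. For a candidate $G_{j+1}$, put
$$
n_j=\Big\lceil j\sum_{i\le j+1}\log N_i\Big\rceil .
$$
Let $B_j$ be the event that the $\Theta^j$-ray sees $G_{j+1}$ no later than the end of its $n_j$-th cycle after $\tau_j$. Fix $t_0$ such that $\tau_j>t_0$ has probability at most $2^{-j-2}$. On $B_j\cap\{\tau_j\le t_0\}$, one of the following happens.
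\begin{itemize}
\item Some particle born in $(0,t_0]$ lies in $G_{j+1}$.
\item The ray passes through a particle born in $[0,t_0]$ that lies in $G_j$, follows $R_j$ from there, and sees $G_{j+1}$ within $n_j$ cycles.
\end{itemize}
Sum over these particles, using \eqref{e:births} and Lemma \ref{l:R}(2). We find that $B_j$ has probability at most
$$
2^{-j-2}+C(1+n_j)\|G_{j+1}\|,
$$
where $C$ depends only on $t_0$ and $G_1,\dots,G_j$. Now $n_j=O(\log K_{j+1})$, while $\|G_{j+1}\|=O(K_{j+1}^{-\delta_{j+1}})$. We can therefore choose $K_{j+1}$ so large that $B_j$ has probability at most $2^{-j-1}$ and $\|G_{j+1}\|\le2^{-j-1}$.

The event $B_*=\bigcap_jB_j^c$ has probability at least $1/2$. On $B_*$ the times $\tau_j$ increase, and the $\Theta^\infty$-ray agrees with the $\Theta^j$-ray before $\tau_{j+1}$. Its fissions in $[\tau_j,\tau_{j+1})$ have index $j$, and it completes at least $n_j$ cycles of $R_j$ in this interval. In particular $\tau_j\to\infty$.

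\medskip
\emph{Step 2: the mass along the ray.} Work on $B_*$, and let $D_t^\infty=-\log\Theta^\infty_\omega(\xi_t)$. Suppose $\tau_J\le t<\tau_{J+1}$ with $J\ge2$. For $j\le J$, let $t_j=t\wedge\tau_{j+1}-\tau_j$. In this stretch of length $t_j$ the ray completes at least $t_j/\kappa_j-1$ cycles of $R_j$, and each of them adds at least $\log N_j\ge1$ to $D^\infty$. Hence
$$
D_t^\infty\ge\sum_{j\le J}h_jt_j-\sum_{j\le J}\log N_j,
\qquad
D^\infty_t\ge n_{J-1}\ge(J-1)\sum_{j\le J}\log N_j .
$$
Together these give $\frac J{J-1}D_t^\infty\ge\sum_{j\le J}h_jt_j$. Since $\sum_{j\le J}t_j=t$, it follows from \eqref{e:hj} that
\begin{equation}\label{e:Dinf}
\liminf_{t\to\infty}D^\infty_t/t\ge\lambda/\alpha\qquad\text{on }B_* .
\end{equation}

\medskip
\emph{Step 3: charging all surviving children.} Let $\Theta'$ agree with $\Theta^\infty$, except that at a fission of index $j\ge1$ it makes, with probability $\eta_j\in(0,1)$, a uniform choice among the surviving children instead. Then $\Theta'$ is a flow rule.

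On $B_*$, the $\Theta^\infty$-ray has finitely many fissions of each index. We can thus take the $\eta_j$ so small that, with probability at least $1/4$, the event $B_*$ occurs and no exceptional choice is ever made. On this event the two rays coincide. At each fission, $\Theta^\infty$ is uniform on a subset of the surviving children, so $\Theta'$ gives each member of this subset at most the probability that $\Theta^\infty$ does. Hence $\Theta'_\omega(\xi_t)\le\Theta^\infty_\omega(\xi_t)$ along the common ray.

Let $\Gamma$ be the set of pairs $(\omega,\xi)$ such that $\xi$ has infinitely many fissions, their indices tend to infinity, and
$$
\liminf_{t\to\infty}\frac{-\log\Theta'_\omega(\xi_t)}t\ge\frac\lambda\alpha .
$$
This set is shift-invariant. By \eqref{e:Dinf}, the function $g(\omega)=\Theta'_\omega(\Gamma)$ is positive with positive probability. Lemma \ref{l:01}, applied to $\{g=0\}\cup S^c$, shows that $g>0$ a.s.\ on $S$.

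\medskip
\emph{Step 4: conditioning.} Let $\Theta$ choose a child $v$ with probability proportional to its $\Theta'$-probability times $g(\omega^v)$. This is a flow rule, and it is invariant under relabelling. For $u\in L_t$,
$$
\Theta_\omega(u)=\Theta'_\omega(u)\,\frac{g(\omega^{u,t})}{g(\omega)}\le\frac{\Theta'_\omega(u)}{g(\omega)},
\qquad\text{and}\qquad \Theta_\omega=\Theta'_\omega(\,\cdot\mid\Gamma).
$$
So for the rule $\Theta$ we have $(\omega,\xi)\in\Gamma$ and $\liminf_tD_t/t\ge\lambda/\alpha$, $\bP$-a.s.

If $\Theta$ had a stationary law, the indices of the first fissions of the trees $\omega_n$ would form a stationary sequence of finite random variables tending to infinity. This is impossible. By part (1) of the theorem, $\dim\Theta\le\lambda/\alpha$. Hence $\liminf_tD_t/t=\lambda/\alpha$, $\bP$-a.s.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:drop}.]
Statement (i) says that $\alpha>1$. Assume this. Then $W$ is non-degenerate by Lemma \ref{l:mom}(2). A flow rule of dimension $\lambda$ has a stationary law by Theorem \ref{t:stat}(1), so it equals $\UNIF$ by Lemma \ref{l:unif}. Since no rule has dimension above $\lambda$, (ii) follows.

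Now let $\alpha=1$, and suppose that $W$ is non-degenerate. Theorem \ref{t:stat}(2) provides a flow rule of dimension $\lambda$ without a stationary law. By Lemma \ref{l:unif}, this rule is not $\UNIF$. So (ii) fails.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{c:GW}.]
If $E(L\log L)<\infty$, the first assertion follows from Theorem \ref{t:drop} and the Kesten--Stigum theorem. If $E(L\log L)=\infty$, then $\alpha=1$, and $\UNIF$ is defined in \cite{LPP2} through the Seneta--Heyde norming. A\"id\'ekon \cite{Ai} proved that it then has dimension $0$. The rule of Theorem \ref{t:stat}(2) has dimension $\log m$, so it is again a counterexample to \eqref{conj}.

If $\alpha=\infty$, every rule of positive dimension has a stationary law, by Theorem \ref{t:stat}(1). Conversely, if a stationary law exists, then by Lemma \ref{l:erg}(2) the dimension is the stationary mean of $D_1$. This mean is positive, because $D_1>0$ whenever the root has at least two children.
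\end{proof}

\end{document}
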